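\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{defin}[equation]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fE}{\mathfrak{E}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}
\allowdisplaybreaks

\begin{document}

\title[A sharp variation condition in $t$]{The Dirichlet and Regularity problem under a sharp variation condition in the transversal direction}
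\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L=-\Div(A\nabla\cdot)$ be a real elliptic operator on the upper half space, and let $N_A(\eps)$ be the averaged number of jumps of size $\eps$ that $A$ makes in the transversal variable $t$. If $\int_0 N_A(\eps)^{1/2}d\eps<\infty$, then the elliptic measure is $A_\infty$, and solvability of the adjoint Dirichlet problem in $L^{p'}$ implies solvability of the Regularity problem in $\dot W^{1,p}$. The same holds for sums of products of such coefficients with Dahlberg--Kenig--Pipher matrices. In particular, an $L^1$ Carleson condition on $\partial_tA$ suffices in every dimension, and so does a Carleson condition on the $q$-variation for $q<2$. The integral condition is sharp for both conclusions, and no $L^q$ Carleson condition on $t\partial_tA$ with $q>1$ suffices. We also show that in general the Dirichlet problem does not imply the Regularity problem, even for continuous diagonal matrices.
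\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega:=\R^n\times(0,\infty)$, $n\ge1$, and $L:=-\Div(A\nabla\cdot)$. The matrix $A(x,t)$ is real, measurable and possibly nonsymmetric, and for some $\lambda>0$
\begin{equation}\label{eq:ell}
A\xi\cdot\xi\ge\lambda|\xi|^2\quad(\xi\in\R^{n+1}),\qquad |A|\le\lambda^{-1}\qquad\text{a.e. in }\Omega .
\end{equation}
We study the Dirichlet problem $(\mathrm D)^L_p$ with data in $L^p$ and the Regularity problem $(\mathrm R)^L_p$ with data in $\dot W^{1,p}$ (see Definition~\ref{def:DR}). Both can fail for every $p$ \cite{CFK,MM}, so a condition on $A$ is needed.

Two classical conditions give solvability of each problem for some $p$. The first is that $A$ does not depend on $t$; see \cite{JK,KKPT,HKMP1} for the Dirichlet problem and \cite{KP93,HKMP2} for the Regularity problem. The second is the Dahlberg--Kenig--Pipher condition. We call a bounded matrix function $D$, elliptic or not, a \emph{DKP matrix} if
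\[
\Big(\osc_{B((x,t),t/2)}D\Big)^2\,\frac{dxdt}{t}\quad\text{is a Carleson measure,}
\]
where $\osc$ is the essential oscillation. For this class see \cite{KP01,DPP} and \cite{DHP,MPT,Fen}, respectively.

It is always true that $(\mathrm R)^L_p$ implies $(\mathrm D)^{L^*}_{p'}$ \cite{KP93,DFM}. The converse holds in the two classes above. By Shen \cite{Shen}, it also holds as soon as $(\mathrm R)^L_q$ is solvable for a single $q$. It can fail on rough domains \cite{Gal}. Whether it holds for all operators on Lipschitz domains is recorded as an open question in \cite{Ulm25}.

Ulmer relaxed $t$-independence to the mixed $L^1$--$L^\infty$ condition
\begin{equation}\label{eq:mixed}
\int_0^\infty\|\partial_tA(\cdot,t)\|_{L^\infty(\R^n)}\,dt<\infty .
\end{equation}
Assuming \eqref{eq:mixed} and $|\partial_tA|\le C/t$, he solved the Dirichlet problem for some $p$ in \cite{Ulm23} and proved $(\mathrm D)^{L^*}_{p'}\Rightarrow(\mathrm R)^L_p$ in \cite{Ulm25}; see also \cite{UlmR}. The localized form of \eqref{eq:mixed} is the $L^1$ Carleson condition
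\begin{equation}\label{eq:L1}
\sup_{z,r}\ \fint_{\Delta(z,r)}\int_0^r\|\partial_tA(\cdot,t)\|_{L^\infty(\Delta(x,t))}\,dtdx<\infty,
\end{equation}
where $\Delta(x,r):=\{y\in\R^n:|y-x|_\infty<r\}$. Ulmer states it with a supremum over Whitney balls, and his version implies \eqref{eq:L1} by a covering argument. Under that version the Dirichlet problem is solved in \cite{Ulm23} for $n=1$ only, and \cite[Section 6]{Ulm25} leaves open whether the key lemmas for the Regularity problem remain true.

We show that \eqref{eq:L1} suffices for both problems in all dimensions, and we find the actual threshold. It does not involve $\partial_tA$, but the number of times that $A$ changes by a given amount.

\begin{defin}
Let $b$ be a bounded Borel function on $\Omega$, with scalar, vector or matrix values. Let $J^r_\eps b(x)$ be the supremum of all $j\ge0$ for which there are $0<s_1<t_1\le s_2<t_2\le\dots<t_j\le r$ with
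\[
\|b(\cdot,t_i)-b(\cdot,s_i)\|_{L^\infty(\Delta(x,s_i))}>\eps\qquad\text{for }i=1,\dots,j.
\]
This is a lower semicontinuous function of $x$. We set
\[
N_b(\eps):=\sup_{z,r}\fint_{\Delta(z,r)}J_\eps^rb(x)\,dx,\qquad [b]:=\int_0^\infty N_b(\eps)^{1/2}\,d\eps .
\]
\end{defin}

Note that $N_b$ is nonincreasing and vanishes for $\eps\ge2\sup|b|$.

\begin{thm}\label{thm:main}
Let $A$ satisfy \eqref{eq:ell}. Assume that $[A]<\infty$ or, more generally, that
\begin{equation}\label{eq:class}
A=b_1D_1+\dots+b_mD_m,
\end{equation}
where the $b_i$ are bounded real functions with $[b_i]<\infty$ and the $D_i$ are real DKP matrices. Then:
\begin{enumerate}[(i)]
\item the elliptic measures of $L$ and $L^*$ belong to $A_\infty$, so $(\mathrm D)^L_q$ and $(\mathrm D)^{L^*}_q$ are solvable for some $q<\infty$;
\item for every $1<p<\infty$, $(\mathrm R)^L_p$ is solvable if and only if $(\mathrm D)^{L^*}_{p'}$ is solvable.
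\end{enumerate}
In particular, $(\mathrm R)^L_p$ is solvable for some $p>1$.
\end{thm}

The class \eqref{eq:class} contains the $t$-independent matrices, the DKP matrices, and their sums and products. As far as we know, the theorem is new already for $A=A_0(x)+D(x,t)$. The class is stable under multiplication by bounded functions of $x$. Hence the theorem also holds above a Lipschitz graph, with $t$ the height above the graph.

\begin{cor}\label{cor:main}
Let $A$ satisfy \eqref{eq:ell}. The conclusions of Theorem~\ref{thm:main} hold in each of the following cases, without any pointwise bound on $\partial_tA$.
\begin{enumerate}[(a)]
\item $A$ is weakly differentiable in $t$ and satisfies \eqref{eq:mixed} or \eqref{eq:L1}.
\item For some $1\le q<2$ we have
\[
\sup_{z,r}\fint_{\Delta(z,r)}\ \sup_{0<t_0<\dots<t_j\le r}\ \sum_{i=1}^j\|A(\cdot,t_i)-A(\cdot,t_{i-1})\|^q_{L^\infty(\Delta(x,t_{i-1}))}\,dx<\infty .
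\]
\end{enumerate}
\end{cor}

In analogy with the DKP condition, one might hope that it is enough for $t|\partial_tA|^2dxdt$ to be a Carleson measure. This is false, and the condition $[A]<\infty$ cannot be weakened in either part of Theorem~\ref{thm:main}.

\begin{thm}\label{thm:sharp}
Let $n\ge1$. Let $\Phi:(0,1]\to(0,\infty)$ be such that $\eps\Phi(\eps)$ is nonincreasing and $\int_0^1\Phi(\eps)^{1/2}d\eps=\infty$. There are two matrices $A$ with $|A-I|\le\frac12$, each satisfying
\begin{gather}
J^r_\eps A(x)\le C\Phi(\eps)\qquad\text{for all $x$, $r$ and }0<\eps\le1,\label{eq:sharp1}\\
t\partial_tA\in L^\infty(\Omega),\qquad\int_0^\infty\|t\partial_tA(\cdot,t)\|^q_{L^\infty(\R^n)}\frac{dt}t<\infty\quad\text{for all }q>1,\label{eq:sharp2}
\end{gather}
with the following properties.
\begin{enumerate}[(a)]
\item The first is symmetric, and $(\mathrm D)^L_p$ is solvable for no $p\in(1,\infty)$.
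\item For the second, $(\mathrm D)^{L^*}_{p'}$ is solvable for every $p\in(1,\infty)$, but $(\mathrm R)^L_p$ is solvable for none.
\end{enumerate}
\end{thm}

For $\Phi(\eps)=\eps^{-2}\log^{-2}(e^2/\eps)$ we have $\int_0^1\eps\Phi(\eps)d\eps<\infty$. Thus these examples satisfy the condition in Corollary~\ref{cor:main}(b) with $q=2$, and the range $q<2$ is optimal. Part (b) of Theorem~\ref{thm:sharp} answers the open question above in the negative. Without \eqref{eq:sharp1} and \eqref{eq:sharp2}, there is a much simpler example, which is also symmetric.

\begin{thm}\label{thm:sym}
For all $n\ge1$ and $\delta\in(0,1)$ there is $a\in C^\infty(\Omega)\cap C(\overline\Omega)$ with $|a-1|\le\delta$ such that, for $A=\operatorname{diag}(a,1,\dots,1)$, the problem $(\mathrm D)^L_p$ is solvable for every $p\in(1,\infty)$ and $(\mathrm R)^L_p$ is solvable for none.
\end{thm}

Sharpness refers to bounds on $N_A$; we do not claim that $[A]<\infty$ is necessary for an individual operator. We also keep local $L^\infty$ norms throughout, and so we do not cover the $L^2$-averaged DKP condition of \cite{Fen}. For $n\geq2$, Theorem~\ref{thm:main} has no analogue for the Neumann problem, by the counterexamples of Mourgoglou \cite{Mou}.

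\subsection*{Overview of the proof}
At each dyadic height we freeze $A$ and solve a cell problem in $x$, which gives a corrector and a flux corrector. These objects come from homogenization \cite{ShenL}, and periodic correctors were used to study elliptic measure in \cite{DGMQ}. That the Kato estimate controls $t$-independent operators goes back to \cite{HKMP1}. In Section~\ref{sec:cell} we prove a Carleson bound for the correctors. For this we approximate $A$ within $2^{-i}$ by piecewise $t$-independent matrices. By analyticity, passing from one approximation to the next costs about $2^{-i}N_A(2^{-i})^{1/2}$. The decomposition into step functions is modelled on the multiplier theorem of Coifman, Rubio de Francia and Semmes \cite{CRS}.

In Section~\ref{sec:corr} we join the frozen correctors and obtain approximate solutions in $\Omega$. Section~\ref{sec:proof} deduces both parts of Theorem~\ref{thm:main} from them. For (i) we use a corrected version of the weight $t/A_{n+1,n+1}$ of \cite{KP01}. For (ii) we compare the solution with an extension of its data and use the duality argument of \cite{KP95}; compare \cite{MPT,Fen,Ulm25,PPU}. Section~\ref{sec:counter} contains the counterexamples. The one for the Dirichlet problem is a Riesz product, in the tradition of \cite{MM,CFK,FKP}.

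\section{Preliminaries}

\subsection{Notation and setting}
\begin{itemize}
\item Vectors are written $V=(V_\parallel,V_\perp)\in\mathbb C^n\times\mathbb C$. The symbol $\nabla$ is the full gradient, so $\nabla\phi=(\nabla_x\phi,0)$ if $\phi=\phi(x)$. Matrices carry the Hilbert--Schmidt norm, and we decrease $\lambda$ so that also $|I|\le\lambda^{-1}$.
\item $\cD_k$ is the set of dyadic cubes in $\R^n$ of side $2^k$. For $Q\in\cD_k$ we put $\ell(Q)=2^k$, $k(Q)=k$ and $W_Q=Q\times[2^k,2^{k+1})$.
\item $\sigma_t(x):=t^{-n}\sigma(x/t)$. We fix an even $\rho\in C_c^\infty(B(0,1))$ with $\rho\ge0$ and $\int\rho=1$.
\item With $\Gamma(x)=\{(y,t):|y-x|<t\}$, we set $\cN(F)(x)=\sup_{\Gamma(x)}|F|$ and
\[
\tilde\cN(F)(x)=\sup_{(y,t)\in\Gamma(x)}\fint_{B((y,t),t/4)}|F|,\qquad
\cA(F)(x)=\Big(\int_{\Gamma(x)}|F|^2\frac{dydt}{t^{n+1}}\Big)^{1/2}.
\]
Other apertures and Whitney balls give equivalent $L^p$ norms. For gradients of solutions, so do $L^2$ averages in $\tilde\cN$.
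\item $\dot W^{1,2}_0$ is the completion of $C_c^\infty(\Omega)$ in the norm $\|\nabla\cdot\|_{L^2}$. For $f\in C_c^\infty(\R^n)$, $u_f$ is the finite energy solution of $Lu=0$ with trace $f$. We write $\omega_L$ for the elliptic measure.
\end{itemize}

\begin{defin}\label{def:DR}
$(\mathrm D)^L_p$ is solvable if $\|\cN(u_f)\|_p\le C\|f\|_p$ for all $f\in C_c^\infty(\R^n)$. $(\mathrm R)^L_p$ is solvable if $\|\tilde\cN(\nabla u_f)\|_p\le C\|\nabla f\|_p$ for all such $f$.
\end{defin}

\subsection{Carleson sequences and tent spaces}
Numbers $a_Q\ge0$ form a \emph{Carleson sequence} if $\sum_{Q\subset R}a_Q^2|Q|\le C|R|$ for all dyadic cubes $R$. Such a sequence is bounded. Functions $(h_k)_{k\in\mathbb Z}$ on $\R^n$ form a \emph{Carleson family} if $(\fint_Q|h_{k(Q)}|^2)^{1/2}$ is a Carleson sequence. In that case $(h_{k+1})_k$ is a Carleson family as well.

For $P,Q\in\cD_k$ and $\kappa>0$, put $w_\kappa(P,Q)=\exp(-\kappa2^{-k}\dist(P,Q))$. Then
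\begin{equation}\label{eq:tails}
(a_Q)\text{ Carleson}\quad\Longrightarrow\quad\Big(\sum_{P\in\cD_{k(Q)}}w_\kappa(P,Q)\,a_P^2\Big)^{1/2}\text{ Carleson}.
\end{equation}
To see this, write $P=Q+\ell(Q)j$ with $j\in\mathbb Z^n$. For fixed $j$ and $Q\subset R$ these cubes lie in $(2|j|+1)R$, so they contribute at most $Ce^{-\kappa|j|}(1+|j|)^n|R|$.

We use three classes of functions on $\Omega$. We write $E\in\cB$ if $(\fint_{W_Q}|E|^2)^{1/2}$ is bounded, and $E\in\cC$ if it is a Carleson sequence. The latter means that $|E|^2dxdt/t$ is a Carleson measure. We write $E\in\cC_\infty$ if $\|E\|_{L^\infty(W_Q)}$ is a Carleson sequence. Clearly $\cC_\infty\cdot\cB\subset\cC\subset\cB$.

For $1<p<\infty$ and $E\in\cC$, \cite[Theorems 1 and 2]{CMS} give
\begin{equation}\label{eq:tent}
\int_\Omega|FG|\frac{dxdt}t\lesssim\|\cA(F)\|_p\|\cA(G)\|_{p'},\qquad\|\cA(EF)\|_p\lesssim\|\cN(F)\|_p.
\end{equation}
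If $\sigma\in C_c^\infty(\R^n)$ has mean zero and $K\in\cB$, then
\begin{equation}\label{eq:LP}
\|\cA(K\,\sigma_t*g)\|_p\lesssim\|g\|_p .
\end{equation}
For $K=1$ this is the Littlewood--Paley inequality. For general $K$, Sobolev's inequality bounds $\sup_{W_Q}|\sigma_t*g|$ by the $L^2(W_Q)$ averages of $t^j\nabla^j(\sigma_t*g)$, $j\le n+1$. These are again convolutions of $g$ with kernels of mean zero.

\subsection{Known results}
The first result is the quadratic estimate form of the Kato square root theorem for systems.

\begin{prop}[\cite{AHMT}; see also \cite{AKM}]\label{prop:kato}
Let $\mathbb B(x)$, $x\in\R^n$, be measurable linear maps of $\mathbb C^{N\times n}$ with $\operatorname{Re}\mathbb B\xi\cdot\bar\xi\ge\mu|\xi|^2$ and $|\mathbb B|\le\mu^{-1}$. Let $\mathcal L=-\Div_x\mathbb B\nabla_x$. Then
\[
\int_0^\infty\|r(1+r^2\mathcal L)^{-1}\Div_x g\|_2^2\,\frac{dr}r\le C(n,N,\mu)\|g\|_2^2 .
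\]
\end{prop}

The operators $(1+s^2\mathcal L)(1+r^2\mathcal L)^{-1}$ are uniformly bounded on $L^2$ for $r\le s\le2r$. Hence the integral may be replaced by the sum over $r=\eta2^k$, $k\in\mathbb Z$, for any $\eta>0$.

\begin{prop}[\cite{KKiPT}]\label{prop:cme}
Suppose that every solution of $Lu=0$ with $|u|\le1$ satisfies $\int_0^r\int_{\Delta(z,r)}t|\nabla u|^2dxdt\le Cr^n$ for all $z,r$. Then $\omega_L\in A_\infty$.
\end{prop}

The next result is due to \cite{KP95,DFM}. We quote it in the form of \cite[Theorem 2.5]{Fen}. For compact $\mathcal K\subset\Omega$, let $\tilde\cN_{\mathcal K}$ be $\tilde\cN$ with the supremum restricted to $(y,t)\in\mathcal K$.

\begin{prop}\label{prop:dual}
Let $1<p<\infty$ and let $(\mathrm D)^{L^*}_{p'}$ be solvable. For every $\mathcal K$ and every $F\in L^1_{loc}(\Omega;\R^{n+1})$ there is a bounded, compactly supported $h$ with $\|\tilde\cN_{\mathcal K}(F)\|_p\le2\int_\Omega F\cdot h$ such that the solution $v\in\dot W^{1,2}_0$ of $L^*v=-\Div h$ satisfies $\|\cA(t\nabla v)\|_{p'}\le C$. The constant is independent of $F$ and $\mathcal K$.
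\end{prop}

Finally, we use three standard facts (see \cite{CFMS,KKPT}).
\begin{itemize}
\item $(\mathrm D)^L_{p'}$ is solvable if and only if $\omega_L$ is in the reverse H\"older class $B_p$.
\item Two positive solutions that vanish on a boundary cube are comparable near a smaller cube, up to their ratio at a corkscrew point (the comparison principle).
\item For $X$ outside a fixed dilate of $\Delta(y,s)\times(0,s)$,
\begin{equation}\label{eq:cfms}
\omega_L^X(\Delta(y,s))\approx s^{n-1}G_L(X,(y,s)),
\end{equation}
where the Green function $G_L(X,\cdot)$ is a solution for $L^*$ away from $X$.
\end{itemize}

\section{Carleson bounds for the frozen cell problems}\label{sec:cell}

\subsection{The cell problem}
Let $\fE_\mu$ be the compact convex set of complex $(n+1)\times(n+1)$ matrices $M$ with $\operatorname{Re}M\xi\cdot\bar\xi\ge\mu|\xi|^2$ and $|M|\le\mu^{-1}$. If $\mu\le1$, $M\in\fE_\mu$ and $|Z|\le\mu/2$, then $M+Z\in\fE_{\mu/2}$.

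Fix a coordinate vector $e\in\R^{n+1}$. For $k\in\mathbb Z$ put $\ell=2^k$ and $r=\eta\ell$, where $\eta=\eta(n,\lambda)\in(0,1)$ is chosen below. All equations on $\R^n$ are solved among functions which, together with their gradients, are uniformly locally in $L^2$.

Let $\mathbb B$ be as in Proposition~\ref{prop:kato}, and let $G,h$ be uniformly locally in $L^2$. The equation $U-r^2\Div_x(\mathbb B\nabla_x U+G)=rh$ has a unique solution, and for $Q\in\cD_k$
\begin{equation}\label{eq:energy}
\fint_Q|U/\ell|^2+|\nabla U|^2\lesssim\sum_{P\in\cD_k}w_\kappa(P,Q)\fint_P|G|^2+|h|^2 .
\end{equation}
The estimate follows by testing with $\bar Ue^{-\kappa|x-x_Q|/\ell}$, where $x_Q$ is the center of $Q$ and $\kappa=\kappa(n,N,\mu)$ is small. Existence follows from the estimate by truncating the data.

Given a measurable $M:\R^n\to\fE_{\lambda/8}$, define $\phi$, $F$, $\nu$ and $\psi$ by
\begin{equation}\label{eq:cell}
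F=M(e+\nabla\phi),\qquad\phi=r^2\Div_xF_\parallel,\qquad\nu-r^2\Delta_x\nu=F_\perp,\qquad\psi=r^2\nabla_x\nu .
\end{equation}
In particular $F_\perp=\nu-\Div_x\psi$. We set $\Xi_k(M):=\ell^{-1}(\phi,\psi)$.

\begin{lemma}\label{lem:cell}
Let $M,M':\R^n\to\fE_{\lambda/8}$ and $Q\in\cD_k$.
\begin{enumerate}[(i)]
\item $\fint_Q|\Xi_k(M)|^2+|\nabla\phi|^2+|\nabla\psi|^2\lesssim1$.
\item $\fint_Q|\Xi_k(M)-\Xi_k(M')|^2\lesssim\sum_{P\in\cD_k}w_\kappa(P,Q)\|M-M'\|^2_{L^\infty(P)}$.
\item If $M$ depends affinely on finitely many complex parameters, then $\Xi_k(M)\in L^2(Q)$ is holomorphic in them.
\item If $M=I$ outside a cube $S$, then $\sum_{k\in\mathbb Z}\|\Xi_k(M)\|_{L^2(\R^n)}^2\lesssim|S|$.
\item If $\eta$ is small enough and $M$ is real, then $|\phi|\le\ell/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\psi_i-r^2\Delta_x\psi_i=r^2\partial_iF_\perp$. Hence $U=(\phi,\delta\psi)$ solves a triangular system $U-r^2\Div_x(\mathbb B\nabla_xU+g)=0$. Its diagonal blocks are the upper left $n\times n$ block of $M$ and identity matrices, and its off-diagonal blocks are $O(\delta)$. So $\mathbb B$ satisfies the hypothesis of Proposition~\ref{prop:kato} for a small $\delta=\delta(n,\lambda)$. Both $\mathbb B$ and $g$ are affine functions of $M(x)$.

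Now (i) is \eqref{eq:energy}. For (ii), apply \eqref{eq:energy} to $U-U'$ with $G=(\mathbb B-\mathbb B')\nabla_x U'+g-g'$, and use (i). Part (iii) follows from the Neumann series, which converges by \eqref{eq:energy}. In (iv), $g$ is constant outside $S$. We subtract this constant and apply Proposition~\ref{prop:kato}.

For (v), note that \eqref{eq:energy} on cubes of side $r$ bounds the $L^2$ averages of $\phi$ on such cubes by $Cr$. Moser's estimate for the scalar equation of $\phi$ (\cite[Theorem 8.17]{GT}, or Sobolev's inequality if $n=1$) then gives $|\phi|\le C_0r$ with $C_0=C_0(n,\lambda)$. Take $\eta\le1/(4C_0)$.
\end{proof}

\subsection{Piecewise $t$-independent coefficients}
Fix a dyadic cube $R$. For a sequence $\mathbf M=(M_k)_{k\le k(R)}$ of maps $\R^n\to\fE_{\lambda/8}$, let
\[
\Xi(\mathbf M):=(\Xi_k(M_k))_{k\le k(R)},\qquad\|\Xi(\mathbf M)\|_R^2:=\sum_{k\le k(R)}\int_R|\Xi_k(M_k)|^2 .
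\]
Let $\cT$ be a family of dyadic subcubes of $R$ with $R\in\cT$. For $Q\subset R$, let $Q^*$ be the smallest cube of $\cT$ that contains $Q$. We call $\mathbf M$ \emph{adapted} to $\cT$ if $M_{k(Q)}=M_{k(Q^*)}$ on $Q$ for every dyadic $Q\subset R$.

\begin{lemma}\label{lem:step}
If $\mathbf M$ is adapted to $\cT$, then $\|\Xi(\mathbf M)\|_R^2\lesssim\sum_{S\in\cT}|S|$.
\end{lemma}

\begin{proof}
Fix $S\in\cT$ and let $\mathcal S=\{Q\subset R:Q^*=S\}$. Let $M^S$ be equal to $M_{k(S)}$ on $S$ and to $I$ elsewhere. Then $M_k=M^S$ on each cube of $\mathcal S\cap\cD_k$. For $Q\in\mathcal S\cap\cD_k$, Lemma~\ref{lem:cell}(ii) gives
\[
\int_Q|\Xi_k(M_k)|^2\lesssim\int_Q|\Xi_k(M^S)|^2+|Q|\sum_{P\in\cD_k\setminus\mathcal S}w_\kappa(P,Q).
\]
We sum over $Q\in\mathcal S$. The first terms add up to at most $C|S|$ by Lemma~\ref{lem:cell}(iv).

For each pair $(P,Q)$ in the second terms, there is a cube $S'$ that contains one of $P,Q$ and is disjoint from the other. Here $S'$ is either $S$ or a maximal cube of $\cT$ strictly inside $S$. For given $S'$, the pairs of side $2^{-j}\ell(S')$ that are separated in this way contribute at most $C2^{-j}|S'|$, by the exponential decay of $w_\kappa$. Since $\sum|S'|\le2|S|$, the second terms also add up to at most $C|S|$. It remains to sum over $S$.
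\end{proof}

\subsection{Coefficients with $[M]<\infty$}

\begin{prop}\label{prop:chain}
Let $M:\Omega\to\fE_{\lambda/4}$ be a Borel function with $[M]<\infty$. Let $t_k\in(2^k,2^{k+1})$ and $M_k=M(\cdot,t_k)$. Then $\|\Xi(\mathbf M)\|_R\lesssim(1+[M])|R|^{1/2}$ for every dyadic cube $R$.
\end{prop}

\begin{proof}
Let $\eps_i=2^{-i}\lambda/32$ for $i\ge0$. We define a family $\cT_i$ by a stopping time. It contains $R$, and with each $S\in\cT_i$ it contains the maximal dyadic cubes $Q\subsetneq S$ for which $\|M_{k(Q)}-M_{k(S)}\|_{L^\infty(Q)}>\eps_i$. If $x\in Q$, then $Q\subset\Delta(x,t_{k(Q)})$. So a point $x$ lies in at most $1+J^{2\ell(R)}_{\eps_i}M(x)$ cubes of $\cT_i$, and
\begin{equation}\label{eq:pack}
\sum_{S\in\cT_i}|S|\lesssim(1+N_M(\eps_i))|R|.
\end{equation}
Define $\mathbf M^i$ by $M^i_{k(Q)}=M_{k(Q^*)}$ on each $Q\subset R$, where $Q^*$ refers to $\cT_i$, and by $M^i_k=M_k$ outside $R$. Then $\mathbf M^i$ is adapted to $\cT_i$, and $\|M_k^i-M_k\|_\infty\le\eps_i$.

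For complex $z$ with $|z|<\lambda/(16\eps_i)=2^{i+1}$, the sequence $\mathbf M^i+z(\mathbf M^{i+1}-\mathbf M^i)$ has values in $\fE_{\lambda/8}$ and is adapted to $\cT_i\cup\cT_{i+1}$. By Lemma~\ref{lem:cell}(iii), Lemma~\ref{lem:step} and \eqref{eq:pack}, its image under $\Xi$ is a holomorphic function of $z$ with values in $\ell^2(L^2(R))$. The norm of this function is at most $C(1+N_M(\eps_{i+1}))^{1/2}|R|^{1/2}$. Comparing $z=1$ with $z=0$ by the Schwarz lemma, we obtain
\[
\|\Xi(\mathbf M^{i+1})-\Xi(\mathbf M^i)\|_R\lesssim2^{-i}(1+N_M(\eps_{i+1}))^{1/2}|R|^{1/2}.
\]
As $N_M$ is nonincreasing, the sum of these bounds is at most $C(1+[M])|R|^{1/2}$. The same bound holds for $\|\Xi(\mathbf M^0)\|_R$, by Lemma~\ref{lem:step}. Finally, $\Xi_k(M_k^i)\to\Xi_k(M_k)$ in $L^2(R)$ for each $k$ by Lemma~\ref{lem:cell}(ii), and Fatou's lemma completes the proof.
\end{proof}

\subsection{Including the DKP factors}

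\begin{prop}\label{prop:frozen}
Let $A$ satisfy \eqref{eq:ell} and \eqref{eq:class}. There are $t_k\in(2^k,2^{k+1})$ such that $A_k:=A(\cdot,t_k)$ satisfies \eqref{eq:ell} a.e. on $\R^n$, $(\Xi_k(A_k))_k$ is a Carleson family, and
\[
\alpha_Q:=\|A-A_k\|_{L^\infty(W_Q)}+\|A_{k+1}-A_k\|_{L^\infty(Q)}\qquad(Q\in\cD_k)
\]
is a Carleson sequence.
\end{prop}

\begin{proof}
Put $b=(b_1,\dots,b_m)$ and $D=(D_1,\dots,D_m)$. For an $m$-tuple $Z$ of matrices, write $Z\cdot b=\sum b_iZ_i$. We normalize so that $|b|\le1$; then $|Z\cdot b|\le|Z|$. Since $N_b(\eps)\le\sum_iN_{b_i}(\eps/m)$, we have $[b]<\infty$.

Let $D_Q$ be the mean of $D$ on $W_Q$, and let $\delta_Q$ be the norm of $D-D_Q$ in $L^\infty(3Q\times(\ell(Q),4\ell(Q)))$. The DKP condition and a covering by small balls show that $(\delta_Q)$ is a Carleson sequence. By Fubini's theorem, we can choose $t_k=\theta2^k$ with $\theta\in(1,2)$ such that $A_k=D(\cdot,t_k)\cdot b(\cdot,t_k)$ satisfies \eqref{eq:ell} a.e., and such that $|D(\cdot,t_j)-D_Q|\le\delta_Q$ a.e. on $3Q$ for all $Q\in\cD_k$ and $j\in\{k,k+1\}$.

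\emph{Step 1: the bound for $\alpha_Q$.} Let $\beta_Q$ be the supremum of $\|b(\cdot,t)-b(\cdot,s)\|_{L^\infty(Q)}$ over $s,t\in[\ell(Q),4\ell(Q)]$. Then $\alpha_Q\lesssim\delta_Q+\beta_Q$. Treating even and odd generations separately, we see that a point $x$ lies in at most $2J_\eps^{4\ell(R)}b(x)$ cubes $Q\subset R$ with $\beta_Q>\eps$. Since $\eps N_b(\eps)^{1/2}\le[b]$,
\[
\sum_{Q\subset R}\beta_Q^2|Q|\lesssim|R|\int_0^\infty\eps N_b(\eps)\,d\eps\le[b]^2|R|.
\]

\emph{Step 2: freezing $D$.} Let $\Pi$ be the nearest point projection onto $\fE_{\lambda/2}$, which is $1$-Lipschitz. Choose a finite set $\mathcal Z$ of $m$-tuples so that each $D_Q$ equals $Z_Q+Y_Q$ with $Z_Q\in\mathcal Z$ and $|Y_Q|\le\lambda/8$. For $Z\in\mathcal Z$ and complex $Y$ with $|Y|<\lambda/4$, set
\[
M^{Z,Y}:=\Pi(Z\cdot b)+Y\cdot b,\qquad M_k^{Z,Y}:=M^{Z,Y}(\cdot,t_k).
\]
This is a Lipschitz function of $b$ with values in $\fE_{\lambda/4}$. So $[M^{Z,Y}]\lesssim[b]$, and Proposition~\ref{prop:chain} applies uniformly in $Z$ and $Y$.

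Let $Q\in\cD_k$. The matrix $A_k-Y_Q\cdot b(\cdot,t_k)$ lies in $\fE_{\lambda/2}$ and is therefore fixed by $\Pi$. Hence
\[
|A_k-M_k^{Z_Q,Y_Q}|\le|A_k-D_Q\cdot b(\cdot,t_k)|\le|D(\cdot,t_k)-D_Q|\qquad\text{a.e. on }\R^n.
\]
On $P\in\cD_k$, the right side is at most $\sum\delta_{P'}$. Here $P'$ runs through a chain of $O(1+2^{-k}\dist(P,Q))$ adjacent cubes from $Q$ to $P$, with $\dist(P',Q)\le\dist(P,Q)$. Lemma~\ref{lem:cell}(ii) now gives
\[
\fint_Q|\Xi_k(A_k)|^2\lesssim\fint_Q|\Xi_k(M_k^{Z_Q,Y_Q})|^2+\sum_{P\in\cD_k}w_{\kappa/2}(P,Q)\delta_P^2 .
\]
The last term is handled by \eqref{eq:tails}. By Lemma~\ref{lem:cell}(iii), the function $Y\mapsto\fint_Q|\Xi_k(M_k^{Z,Y})|^2$ is subharmonic. Thus the first term on the right is at most
\[
C\sum_{Z\in\mathcal Z}\fint_{|Y|<\lambda/4}\fint_Q|\Xi_k(M_k^{Z,Y})|^2\,dx\,dY .
\]
We multiply by $|Q|$, sum over $Q\subset R$, and apply Proposition~\ref{prop:chain} for each $Z$ and $Y$.
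\end{proof}

\section{Correctors in the half space}\label{sec:corr}

In this section $A$ satisfies \eqref{eq:ell} and \eqref{eq:class}. For $Y:\Omega\to\R^n$ we define
\[
\rot Y:=(\partial_tY,-\Div_xY).
\]
This field is divergence free in the sense of distributions.

\begin{prop}\label{prop:corr}
For $j=1,\dots,n+1$ there are $\phi^j\in W^{1,2}_{loc}(\Omega)$, a bounded locally Lipschitz function $\mu^j$, and vector fields $Y^j$ and $E^j$ such that
\begin{equation}\label{eq:structure}
A(e_j+\nabla\phi^j)=\mu^je_{n+1}+\rot Y^j+E^j
\end{equation}
and
\[
|\phi^j|\le t/4,\qquad\nabla\phi^j,\ Y^j/t\in\cB,\qquad E^j\in\cC,\qquad t\nabla\mu^j\in\cC_\infty,\qquad\mu^{n+1}\ge\lambda .
\]
\end{prop}

\begin{proof}
Fix $e=e_j$. Let $\phi_k,F_k,\nu_k,\psi_k$ be the solutions of \eqref{eq:cell} with $M=A_k$ and $r=r_k=\eta2^k$. By Proposition~\ref{prop:frozen} and \eqref{eq:cell}, the following are Carleson families:
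\begin{equation}\label{eq:fam}
2^{-k}\phi_k,\qquad2^{-k}\psi_k,\qquad2^k\Div_xF_{k,\parallel},\qquad2^k\nabla\nu_k .
\end{equation}

\emph{Step 1: consecutive scales.} Let $G=(A_{k+1}-A_k)(e+\nabla\phi_{k+1})$ and $w=\phi_{k+1}-\phi_k$. Then $F_{k+1}-F_k=A_k\nabla w+G$, and
\[
w-r_k^2\Div_x(A_k\nabla w+G)_\parallel=\tfrac34\phi_{k+1}.
\]
We have $\fint_Q|G|^2\lesssim\alpha_Q^2$ for $Q\in\cD_k$. So \eqref{eq:energy}, \eqref{eq:tails} and \eqref{eq:fam} show that $F_{k+1}-F_k$ is a Carleson family.

\emph{Step 2: the averaged normal flux.} Let $\mu_k=\rho_{2^k}*F_{k,\perp}$. These functions are uniformly bounded by Lemma~\ref{lem:cell}(i). Let $Q\in\cD_k$, let $\nu_Q$ be the mean of $\nu_k$ on $Q$, and let $\sigma\in C_c^\infty(B(0,2))$. We insert $F_{k,\perp}=\nu_k-\Div_x\psi_k$, integrate by parts and use Poincar\'e's inequality. This gives
\[
\sup_Q\Big|\sigma_{2^k}*F_{k,\perp}-\nu_Q\int\sigma\Big|^2+\fint_Q|\nu_k-\nu_Q|^2\lesssim_\sigma\fint_{5Q}|2^{-k}\psi_k|^2 .
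\]
Take $\sigma=\rho$, $\sigma=\partial_i\rho$ and $\sigma=\rho_2-\rho$, and note that
\[
\mu_{k+1}-\mu_k=\rho_{2^{k+1}}*(F_{k+1}-F_k)_\perp+(\rho_2-\rho)_{2^k}*F_{k,\perp}.
\]
With Step 1 and \eqref{eq:tails}, we conclude that
\begin{equation}\label{eq:mu}
\Big(\fint_Q|\mu_k-\nu_k|^2\Big)^{1/2}+\sup_Q\big(2^k|\nabla\mu_k|+|\mu_{k+1}-\mu_k|\big)\quad\text{is a Carleson sequence.}
\end{equation}
If $e=e_{n+1}$, then $|e+\nabla\phi_k|\ge1$, and so
\[
F_{k,\perp}=F_k\cdot(e+\nabla\phi_k)-\Div_x(\phi_kF_{k,\parallel})+r_k^{-2}\phi_k^2\ \ge\ \lambda-\Div_x(\phi_kF_{k,\parallel}).
\]
Convolving with $\rho_{2^k}$ yields $\mu_k\ge\lambda-C(\fint_{3Q}|2^{-k}\phi_k|^2)^{1/2}$ on $Q$. Therefore, when $e=e_{n+1}$, we may replace $\mu_k$ by $\max(\mu_k,\lambda)$, and \eqref{eq:mu} remains true.

\emph{Step 3: interpolation in $t$.} For $t=(1+\tau)2^k$ with $0\le\tau\le1$, put $\phi(x,t)=(1-\tau)\phi_k(x)+\tau\phi_{k+1}(x)$. Define $F,\nu,\psi,\mu$ in the same way, and let
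\[
Y:=tF_\parallel+\psi .
\]
The bounds for $\phi$, $\nabla\phi$, $Y$ and $\mu$ follow from Lemma~\ref{lem:cell}(i),(v) and \eqref{eq:mu}. Since $F_\perp=\nu-\Div_x\psi$, the identity \eqref{eq:structure} holds with
\[
E=\big[A(e+\nabla\phi)-F\big]-\big(t\partial_tF_\parallel+\partial_t\psi,\ -t\Div_xF_\parallel\big)+(\nu-\mu)e_{n+1}.
\]
The last two terms lie in $\cC$ by \eqref{eq:fam}, Step 1 and \eqref{eq:mu}. On $W_Q$, with $Q\in\cD_k$, the first term is bounded by
\[
C2^{-k}(|\phi_k|+|\phi_{k+1}|)+C\alpha_Q(1+|\nabla\phi_k|+|\nabla\phi_{k+1}|).
\]
Hence it lies in $\cC$ too.
\end{proof}

From now on we write $\boldsymbol\mu=(\mu^1,\dots,\mu^{n+1})$ and
\[
K:=1+\sum_j\big(|\nabla\phi^j|+|Y^j|/t\big)\in\cB,\qquad E:=\sum_j|E^j|+Kt|\nabla\boldsymbol\mu|\in\cC .
\]

\begin{lemma}\label{lem:exp}
Let $U_0$ and $\mathbf a=(a_1,\dots,a_{n+1})$ be locally Lipschitz in $\Omega$, and let $U=U_0+\sum_ja_j\phi^j$. Then
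\[
A\nabla U=(\mathbf a\cdot\boldsymbol\mu)e_{n+1}+\rot\Big(\sum_ja_jY^j\Big)+H,\qquad|H|\lesssim|\nabla U_0-\mathbf a|+E|\mathbf a|+Kt|\nabla\mathbf a| .
\]
\end{lemma}

\begin{proof}
We have $\nabla U=(\nabla U_0-\mathbf a)+\sum_j\phi^j\nabla a_j+\sum_ja_j(e_j+\nabla\phi^j)$. Multiply by $A$, insert \eqref{eq:structure}, and use $|a_j\rot Y^j-\rot(a_jY^j)|\le|\nabla a_j||Y^j|$.
\end{proof}

\section{The Dirichlet and Regularity problem}\label{sec:proof}

If $[A]<\infty$, then $A$ has the form \eqref{eq:class}: take its entries as the $b_i$, with constant $D_i$. So we assume \eqref{eq:class}, and we note that this class is closed under transposition.

\subsection{Proof of Theorem~\ref{thm:main}(i)}
It suffices to treat $L$. We use the correctors of $A^T$, and write $\phi=\phi^{n+1}$, $\mu=\mu^{n+1}$ and $Y=Y^{n+1}$.

Let $Lu=0$ and $|u|\le1$. Fix $z$ and $0<2\delta<r$. Choose a smooth $0\le\Psi\le1$ that equals $1$ on $\Delta(z,r)\times(2\delta,r)$, is supported in $\Delta(z,2r)\times[\delta,2r]$, and satisfies $|\nabla\Psi|\lesssim r^{-1}+\delta^{-1}\mathbf 1_{\{\delta<t<2\delta\}}$. Put
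\[
a=\Psi^2/\mu,\qquad U=a(t+\phi).
\]
Then $U\approx t\Psi^2$. Lemma~\ref{lem:exp} with $U_0=ta$ and $\mathbf a=ae_{n+1}$ gives
\[
A^T\nabla U=\Psi^2e_{n+1}+\rot(aY)+H,\qquad|H|\lesssim\Psi\,(E+Kt|\nabla\Psi|).
\]
We test $Lu=0$ with $uU$. The field $\rot(aY)$ lies in $L^2$, is divergence free and has compact support in $\Omega$, so it is orthogonal to $\nabla(u^2)$. Therefore
\[
\mathcal I:=\int_\Omega t\Psi^2|\nabla u|^2\lesssim\int_\Omega U\,A\nabla u\cdot\nabla u=-\frac12\int_\Omega A^T\nabla U\cdot\nabla(u^2)=\frac12\int_\Omega u^2\partial_t(\Psi^2)-\int_\Omega uH\cdot\nabla u .
\]
The first integral on the right is $O(r^n)$. Since $E\in\cC$ and $K\in\cB$, the second is at most
\[
C\mathcal I^{1/2}\Big(\int_0^{2r}\!\!\int_{\Delta(z,2r)}\big(E^2+K^2t^2|\nabla\Psi|^2\big)\frac{dxdt}t\Big)^{1/2}\lesssim\mathcal I^{1/2}r^{n/2}.
\]
As $\mathcal I$ is finite, we get $\mathcal I\lesssim r^n$. Now let $\delta\to0$ and apply Proposition~\ref{prop:cme}.\qed

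\subsection{Proof of Theorem~\ref{thm:main}(ii)}
The implication $(\mathrm R)^L_p\Rightarrow(\mathrm D)^{L^*}_{p'}$ is known \cite{KP93,DFM}. For the converse we use the correctors of $A$. Let $f\in C_c^\infty(\R^n)$ and $f_t=\rho_t*f$. We choose $\mathbf a$ so that the averaged normal flux $\mathbf a\cdot\boldsymbol\mu$ vanishes:
\[
a_j=\partial_jf_t\quad(j\le n),\qquad a_{n+1}=-\frac1{\mu^{n+1}}\sum_{j\le n}\mu^ja_j,\qquad U=f_t+ta_{n+1}+\sum_{j\le n+1}a_j\phi^j .
\]
Put $\Theta=|\partial_tf_t|+t|\nabla\nabla_xf_t|$. Then
\[
|\mathbf a|\lesssim|\nabla_xf_t|,\qquad t|\nabla\mathbf a|\lesssim\Theta+t|\nabla\boldsymbol\mu||\nabla_xf_t|.
\]
For $U_0=f_t+ta_{n+1}$ we have $\nabla U_0-\mathbf a=(\partial_tf_t)e_{n+1}+t\nabla a_{n+1}$. Hence Lemma~\ref{lem:exp} shows that $LU=-\Div H$, where
\[
|H|\lesssim K\Theta+E|\nabla_xf_t| .
\]
Moreover, $|\nabla U|\lesssim K(\Theta+|\nabla_xf_t|)$ and $|U-f_t|\lesssim t|\nabla_xf_t|$.

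Because $\rho$ is even, both $\partial_tf_t$ and $t\nabla\nabla_xf_t$ are convolutions of $\nabla f$ with dilates of $C_c^\infty$ kernels of mean zero. By \eqref{eq:tent}, \eqref{eq:LP} and the maximal theorem,
\begin{equation}\label{eq:ext}
\|\cA(H)\|_p+\|\tilde\cN(\nabla U)\|_p\lesssim\|\nabla f\|_p .
\end{equation}

The function $\Theta+|\nabla_xf_t|$ is at most $C_f(1+t)^{-n-1}$ and vanishes for $|x|>C_f+t$. Since $K,E\in\cB$, it follows that $H$, $\nabla U$ and $(U-f_t)/t$ lie in $L^2(\Omega)$. A cut-off argument gives $U-f_t\in\dot W^{1,2}_0$. Hence $w:=u_f-U$ belongs to $\dot W_0^{1,2}$ and solves $Lw=\Div H$.

Assume now that $(\mathrm D)^{L^*}_{p'}$ is solvable, and take $h$ and $v$ from Proposition~\ref{prop:dual} for $F=\nabla w$. By \eqref{eq:tent} and \eqref{eq:ext},
\[
\tfrac12\|\tilde\cN_{\mathcal K}(\nabla w)\|_p\le\int_\Omega\nabla w\cdot h=\int_\Omega A\nabla w\cdot\nabla v=-\int_\Omega H\cdot\nabla v\lesssim\|\cA(H)\|_p\|\cA(t\nabla v)\|_{p'}\lesssim\|\nabla f\|_p .
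\]
Letting $\mathcal K\uparrow\Omega$ and using \eqref{eq:ext} again, we obtain $\|\tilde\cN(\nabla u_f)\|_p\lesssim\|\nabla f\|_p$.\qed

\subsection{Proof of Corollary~\ref{cor:main}}
In case (b), Chebyshev's inequality gives $N_A(\eps)\lesssim\eps^{-q}$, so $[A]<\infty$. In case (a), we take the representative of $A$ that is locally absolutely continuous on vertical lines. Then
\[
\|A(\cdot,t)-A(\cdot,s)\|_{L^\infty(\Delta(x,s))}\le\int_s^t\|\partial_\tau A(\cdot,\tau)\|_{L^\infty(\Delta(x,\tau))}\,d\tau .
\]
So \eqref{eq:L1}, which follows from \eqref{eq:mixed}, implies (b) with $q=1$.\qed

\section{Counterexamples}\label{sec:counter}

The examples depend only on $x_1$ and $t$, and $A$ acts as the identity in the remaining directions. We therefore construct them for $n=1$. The notation of Sections~\ref{sec:cell}--\ref{sec:proof} is no longer in force.

\begin{lemma}\label{lem:t}
Let $A$ satisfy \eqref{eq:ell} and $Ae_{n+1}=e_{n+1}$. Then $(\mathrm D)^{L^*}_q$ is solvable for all $1<q<\infty$. Suppose also that $Lu=0$ in $\Delta(0,3)\times(0,\infty)$, that $u$ is continuous up to $t=0$ with $u(x,0)=x_1$, and that
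\[
\sup_{0<t<1}\frac{|u(x,t)-x_1|}t\notin L^1(\Delta(0,1)).
\]
Then $(\mathrm R)^L_p$ is solvable for no $1<p<\infty$.
\end{lemma}

\begin{proof}
The function $t$ solves $Lt=0$. Comparing it with $G_{L^*}(X,\cdot)$ and using \eqref{eq:cfms}, we find that the density of $\omega^X_{L^*}$ is comparable to $r^{-n}$ on $\Delta(z,r)$, for $X=(z,Cr)$. This proves the first claim.

Take $f\in C_c^\infty$ with $f=x_1$ on $\Delta(0,3)$. In $\Delta(0,2)\times(0,2)$, the function $|u-u_f|$ is dominated by the solution with the same boundary values. The comparison principle then gives $|u-u_f|\le Ct$ on $\Delta(0,1)\times(0,1)$. By the inequalities of Moser and Poincar\'e, $|u_f(x,t)-u_f(x,t/2)|\lesssim t\,\tilde\cN(\nabla u_f)(x)$, if $\tilde\cN$ has a large enough aperture. Summing over the heights $2^{-j}t$ gives $|u_f(x,t)-f(x)|\lesssim t\,\tilde\cN(\nabla u_f)(x)$. Hence $\tilde\cN(\nabla u_f)\notin L^1(\Delta(0,1))$.
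\end{proof}

\subsection{Proof of Theorem~\ref{thm:sym}}
Take $h\in C_c^\infty(\R)$ with $h(s)=s$ near $0$. Let $\gamma_k=2^k\pi$ and $c_k=\eps k^{-1/2}$ for $k\ge1$, and set
\[
u=x+\sum_k\frac{c_k}{\gamma_k}h(\gamma_kt)\cos(\gamma_kx),\qquad
a=\frac{1-\sum_kc_kh''(\gamma_kt)\sin(\gamma_kx)}{1-\sum_kc_kh(\gamma_kt)\sin(\gamma_kx)} .
\]
The sums are locally finite in $\Omega$. The two sums in $a$ are $O(\eps)$ and tend to $0$ uniformly as $t\to0$. So $a$ has the required properties if $\eps$ is small.

The denominator of $a$ is $u_x$, and the $x$-derivative of the numerator is $-u_{tt}$. Thus $(au_x)_x+u_{tt}=0$. Also $u\to x$ uniformly as $t\to0$. The function $(u-x)/t$ is a lacunary series in $x$ whose $k$-th coefficient is $c_k$ once $\gamma_kt$ is small. Its norms in $L^1(-1,1)$ and $L^2(-1,1)$ are comparable \cite[Chapter V.8]{Zyg}. They tend to infinity as $t\to0$, because $\sum c_k^2=\infty$. Now apply Lemma~\ref{lem:t}.\qed

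\subsection{Proof of Theorem~\ref{thm:sharp}}
Constants may depend on $\Phi(1)$.

\medskip\noindent\textbf{Step 1: levels and blocks.}
The numbers $p_i=2^{-i}\Phi(2^{-i})$, $i\ge0$, are nondecreasing. For $i\ge1$, let $n_i=1+\lfloor2^i(p_i-p_{i-1})\rfloor$. Then
\begin{equation}\label{eq:ni}
\sum_{i\le j}2^{-i}n_i\le1+p_j,\qquad\sum_i2^{-i}n_i^{1/2}=\infty .
\end{equation}
The second claim holds because
\[
\int_0^1\Phi^{1/2}\lesssim\sum_j2^{-j/2}p_j^{1/2}\lesssim p_0^{1/2}+\sum_{i\ge1}2^{-i/2}(p_i-p_{i-1})^{1/2}.
\]
Split the levels $i\ge1$ into consecutive finite groups $I_1,I_2,\dots$ such that
\[
S_l:=\sum_{i\in I_l}2^{-i}n_i^{1/2}\ge l .
\]
Split the indices $k\ge1$ into consecutive blocks $B_1,B_2,\dots$, where $B_l$ has $K_l:=\prod_{i\in I_l}n_i$ elements. For each $i\in I_l$, divide $B_l$ into $n_i$ intervals of equal length $L_i=K_l/n_i$.

Let $\theta_1,\theta_2,\dots$ be independent and uniformly distributed on $\R/2\pi\mathbb Z$. Let $\E_k$ be the conditional expectation given $\theta_1,\dots,\theta_k$, with $\E_0=\E$. For $i\in I_l$ and $k\in B_l$, let $P$ be the interval of level $i$ that contains $k$, and put
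\[
g_k^i=\sin\Big(L_i^{-1/2}\sum_{j\in P}\cos\theta_j\Big).
\]
Put $g_k^i=0$ for all other pairs $(i,k)$, and let
\[
g_k=\frac1{16}\sum_i2^{-i}g_k^i,\qquad X_k=\E_kg_k-\E_{k-1}g_k .
\]
Then $|g_k|\le\frac1{16}$ and $\E g_k=0$.

Let $k\in B_l$. The Lipschitz constant of $g_k$ in $\theta_k$ is at most $\sum_{i\in I_l}2^{-i}L_i^{-1/2}=S_lK_l^{-1/2}$, so $|X_k|\lesssim S_lK_l^{-1/2}$. On the other hand, for $i\in I_l$,
\[
\E[g_k^i\cos\theta_k]=\E\big[\cos\theta_k\sin(L_i^{-1/2}\cos\theta_k)\big]\,\big(\E\cos(L_i^{-1/2}\cos\theta_k)\big)^{L_i-1}\gtrsim L_i^{-1/2}.
\]
Hence $\E[X_k\cos\theta_k]=\E[g_k\cos\theta_k]\gtrsim S_lK_l^{-1/2}$, and so $\E X_k^2\gtrsim S_l^2/K_l$. Define
\[
M_l=\sum_{k\in B_l}X_k,\qquad\Lambda_l=\sum_{k\in B_l}\log\Big(1+\frac{X_k}{1+\E_{k-1}g_k}\Big).
\]
These depend only on the $\theta_j$ with $j\in B_l$. Orthogonality gives $\|M_l\|_2\gtrsim S_l$, and Burkholder's inequality gives $\|M_l\|_4\lesssim S_l$. By H\"older's inequality, and by $\log(1+y)\le y-y^2/4$ for $|y|<1$, we obtain
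\begin{equation}\label{eq:large}
\E|M_l|\gtrsim l,\qquad\E\Lambda_l\le-c\,l^2\quad\text{for some }c>0.
\end{equation}

\medskip\noindent\textbf{Step 2: slopes and fluxes.}
For the two parts of the theorem, define
\begin{align*}
\text{(a)}\quad&s_1=1,& s_{k+1}&=s_k\frac{1+\E_kg_k}{1+\E_kg_{k+1}},& w_k&=(1+g_k)s_k;\\
\text{(b)}\quad&s_1=0,& s_{k+1}&=s_k+\E_k(g_k-g_{k+1}),& w_k&=g_k+s_k .
\end{align*}
In both cases $s_{k+1}$ depends only on $\theta_1,\dots,\theta_k$, and $\E_k(w_{k+1}-w_k)=0$. If $k$ is the last index of $B_l$, then $\E_kg_{k+1}=0$, and telescoping gives
\begin{equation}\label{eq:tele}
\text{(a)}\quad\log s_{k+1}=\Lambda_1+\dots+\Lambda_l,\qquad\qquad\text{(b)}\quad s_{k+1}=M_1+\dots+M_l .
\end{equation}
Let $C_k\ge1$ be increasing constants that bound $|s_j|$, $\sum_i|\partial_{\theta_i}s_j|$ and, in case (a), $1/s_j$, for all $j\le k+1$. Put $\tau_k=c_02^{-k}C_k^{-3}$, where $c_0$ is a small absolute constant.

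\medskip\noindent\textbf{Step 3: separation of scales.}
From now on we substitute $\theta_j=\gamma_jx$. We choose frequencies $1\le\gamma_1<\gamma_2<\dots$ and heights $t_k$. With $t_k'=t_ke^{-2^k}$ and $t_0'=1$, we require
\begin{gather}
C_k\gamma_kt_k\le\tau_kt'_{k-1},\qquad\Big|\int_0^x(w_{k+1}-w_k)\,dy\Big|\le\tau_kt_k'\quad\text{for }|x|\le4,\label{eq:sep}\\
\fint_{-1}^1|M_l|\,dx\ge\E|M_l|-1,\qquad\fint_{-1}^1\Lambda_l\,dx\le\E\Lambda_l+1.\label{eq:equi}
\end{gather}
This can be done in the order $\gamma_1,t_1,\gamma_2,t_2,\dots$. Indeed, write each of the functions $w_{k+1}-w_k$, $|M_l|-\E|M_l|$ and $\Lambda_l-\E\Lambda_l$ as the finite sum of its differences $(\E_j-\E_{j-1})(\cdot)$. Only $j>k$ occur in the first case, and only $j\in B_l$ in the others. Each difference is a continuous function of $\theta_1,\dots,\theta_j$ with mean zero in $\theta_j$. By the Riemann--Lebesgue lemma, its primitive in $x$ tends to zero uniformly on $[-4,4]$ as $\gamma_j\to\infty$. Thus each $\gamma_j$ has to satisfy finitely many largeness conditions, which involve only parameters chosen earlier. After that we take $t_j$ small.

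\medskip\noindent\textbf{Step 4: the matrices.}
Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[0,\infty)$. Put $\chi_k(t)=\chi(2^{-k}\log(t/t_k))$. On the $k$-th layer $t_{k+1}\le t\le t_k$, define
\[
s(x,t)=\chi_ks_k+(1-\chi_k)s_{k+1},
\]
and put $s=s_1$ for $t\ge t_1$. Define $w$ and $g$ in the same way, and set
\[
G(x,t)=\int_0^ts(x,t')\,dt',\qquad V(x,t)=\sum_k\chi_k'(t)\int_0^x(w_{k+1}-w_k)\,dy .
\]
Then $\partial_xV+\partial_tw=0$. By \eqref{eq:sep}, $G$ is $C^1$ in $\Omega$ and tends to zero uniformly as $t\to0$. It also follows from \eqref{eq:sep} that
\begin{equation}\label{eq:slope}
|G(x,t_k')/t_k'-s_{k+1}|\le\frac1{t_k'}\Big(C_kt_{k+1}+\sum_{j>k}C_jt_j\Big)\le3\tau_{k+1}\le1/C_k .
\end{equation}

For a function $Z$ on the part of the $k$-th layer where $|x|\le4$, consider the submultiplicative norm
\[
\|Z\|_k=\sup|Z|+\sup|t\partial_tZ|+\int_{t_{k+1}}^{t_k}\sup_x|\partial_tZ|\,dt .
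\]
On this layer we have $|\partial_xs|\le C_k\gamma_k$ and $|\partial_ts|\le2C_k\chi_k'$. Hence \eqref{eq:sep} gives
\begin{equation}\label{eq:err}
\|G_x\|_k+\|V\|_k\lesssim\tau_k,\qquad\text{and in case (a)}\quad\|1/s\|_k\lesssim C_k^3 .
\end{equation}
Let $\zeta(x)$ be a smooth cut-off that equals $1$ on $[-3,3]$ and is supported in $(-4,4)$. With $\beta=(V-G_x)/s$ in case (a), we define
\[
\text{(a)}\quad A=\begin{pmatrix}1&\zeta\beta\\ \zeta\beta&\dfrac{w-\zeta\beta G_x}s\end{pmatrix},\qquad\qquad
\text{(b)}\quad A=\begin{pmatrix}\dfrac{1+\zeta V}{1+\zeta G_x}&0\\[3mm] \dfrac g{1+\zeta G_x}&1\end{pmatrix}.
\]
For $|x|<3$ we have $A\nabla G=(V,w)$ in case (a), and $A\nabla(x+G)=(1+V,w)$ in case (b). So $G$, respectively $x+G$, is a solution there.

\medskip\noindent\textbf{Step 5: proof of \eqref{eq:sharp1} and \eqref{eq:sharp2}.}
The matrix $A$ is independent of $t$ for $t\ge t_1$. By \eqref{eq:err}, the functions $V$ and $G_x$, and in case (a) also $\beta$ and $\beta G_x/s$, have norm $\|\cdot\|_k\lesssim c_02^{-k}$. They are therefore small, and their total variation in $t$, measured in $L^\infty$, is finite.

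The remaining part of $A$ is $\tilde g:=w/s-1$ in case (a), and $\tilde g:=g$ in case (b). On the $k$-th layer,
\[
\tilde g=\vartheta g_k+(1-\vartheta)g_{k+1},
\]
where $\vartheta=\chi_ks_k/s$ in case (a) and $\vartheta=\chi_k$ in case (b). We have $0\le\vartheta\le1$ and $|\partial_t\vartheta|\lesssim\chi_k'$, since $s_{k+1}/s_k\approx1$ in case (a). In particular, $|A-I|\le\frac12$ if $c_0$ is small. Moreover, $t\chi_k'\lesssim2^{-k}$, and $\chi_k'$ is supported in an interval of logarithmic length $2^k$. As $\sum_k2^{k(1-q)}<\infty$ for $q>1$, we obtain \eqref{eq:sharp2}.

Write $\tilde g=\frac1{16}\sum_i2^{-i}\tilde g^i$, where $\tilde g^i=\vartheta g_k^i+(1-\vartheta)g^i_{k+1}$. There are at most $n_i+1$ indices $k$ with $g_k^i\ne g_{k+1}^i$. Hence $\int_0^\infty\|\partial_t\tilde g^i\|_\infty dt\lesssim n_i$. Given $0<\eps\le1$, choose $j\ge0$ with $2^{-j-1}<\eps\le2^{-j}$. Let $A'$ arise from $A$ by deleting the terms $i>j$ from $\tilde g$. Then $|A-A'|\le\eps/4$, and by \eqref{eq:ni}
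\[
\int_0^\infty\|\partial_tA'(\cdot,t)\|_\infty\,dt\lesssim1+p_j\lesssim\eps\Phi(\eps).
\]
Each jump of $A$ larger than $\eps$ is a jump of $A'$ larger than $\eps/2$. This proves \eqref{eq:sharp1}.

\medskip\noindent\textbf{Step 6: failure of solvability.}
In case (b), we apply \eqref{eq:tele} and \eqref{eq:slope} at the last indices of $B_{l-1}$ and $B_l$. This gives
\[
2\sup_{0<t<1}|G(x,t)|/t\ge|M_l|-2\qquad\text{for all }l\ge2 .
\]
By \eqref{eq:large} and \eqref{eq:equi}, the supremum is not in $L^1(-1,1)$. Lemma~\ref{lem:t} with $u=x+G$ proves (b).

In case (a), \eqref{eq:slope} gives $G(x,t_k')/t_k'\le2s_{k+1}$. By \eqref{eq:large}, \eqref{eq:tele} and \eqref{eq:equi}, as $k$ runs through the last indices of the blocks,
\begin{equation}\label{eq:minus}
\fint_{\Delta(0,1)}\log\frac{G(x,t_k')}{t_k'}\,dx\longrightarrow-\infty .
\end{equation}
Suppose that $\omega_L\in A_\infty$, and let $\mathcal P$ be its density for a fixed distant pole. Then $\log\mathcal P$ is locally integrable. The function $G$ is a positive solution for $L=L^*$ that vanishes on $\Delta(0,3)$. The comparison principle and \eqref{eq:cfms} give $G(x,t)/t\approx\fint_{\Delta(x,t)}\mathcal P$ for $x\in\Delta(0,1)$ and $t<1$. By Jensen's inequality,
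\[
\int_{\Delta(0,1)}\log\frac{G(x,t)}t\,dx\ge-C-\int_{\Delta(0,2)}|\log\mathcal P|\,dx\qquad\text{for all }t<1.
\]
This contradicts \eqref{eq:minus}. Hence $\omega_L\notin A_\infty$, which proves (a).\qed

\begin{thebibliography}{DGMQ}

\bibitem[AHMT]{AHMT} P. Auscher, S. Hofmann, A. McIntosh, P. Tchamitchian, \emph{The Kato square root problem for higher order elliptic operators and systems on $\R^n$}, J. Evol. Equ. 1 (2001).

\bibitem[AKM]{AKM} A. Axelsson, S. Keith, A. McIntosh, \emph{Quadratic estimates and functional calculi of perturbed Dirac operators}, Invent. Math. 163 (2006).

\bibitem[CFK]{CFK} L. Caffarelli, E. Fabes, C. Kenig, \emph{Completely singular elliptic-harmonic measures}, Indiana Univ. Math. J. 30 (1981).

\bibitem[CFMS]{CFMS} L. Caffarelli, E. Fabes, S. Mortola, S. Salsa, \emph{Boundary behavior of nonnegative solutions of elliptic operators in divergence form}, Indiana Univ. Math. J. 30 (1981).

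\bibitem[CMS]{CMS} R. Coifman, Y. Meyer, E. Stein, \emph{Some new function spaces and their applications to harmonic analysis}, J. Funct. Anal. 62 (1985).

\bibitem[CRS]{CRS} R. Coifman, J. L. Rubio de Francia, S. Semmes, \emph{Multiplicateurs de Fourier de $L^p(\R)$ et estimations quadratiques}, C. R. Acad. Sci. Paris 306 (1988).

\bibitem[DFM]{DFM} Z. Dai, J. Feneuil, S. Mayboroda, \emph{Carleson perturbations for the regularity problem}, Rev. Mat. Iberoam. 39 (2023).

\bibitem[DGMQ]{DGMQ} G. David, A. Gloria, S. Mayboroda, S. Qi, \emph{Periodic homogenization and harmonic measures}, arXiv:2504.17396.

\bibitem[DHP]{DHP} M. Dindo\v{s}, S. Hofmann, J. Pipher, \emph{Regularity and Neumann problems for operators with real coefficients satisfying Carleson conditions}, J. Funct. Anal. 285 (2023).

\bibitem[DPP]{DPP} M. Dindo\v{s}, S. Petermichl, J. Pipher, \emph{The $L^p$ Dirichlet problem for second order elliptic operators and a $p$-adapted square function}, J. Funct. Anal. 249 (2007).

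\bibitem[FKP]{FKP} R. Fefferman, C. Kenig, J. Pipher, \emph{The theory of weights and the Dirichlet problem for elliptic equations}, Ann. of Math. 134 (1991).

\bibitem[Fen]{Fen} J. Feneuil, \emph{An alternative proof of the $L^p$-regularity problem for Dahlberg--Kenig--Pipher operators on $\R^n_+$}, arXiv:2310.00645.

\bibitem[Gal]{Gal} J. M. Gallegos, \emph{One-sided Rellich inequalities, Regularity problem and uniform rectifiability}, preprint (2025).

\bibitem[GT]{GT} D. Gilbarg, N. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem[HKMP1]{HKMP1} S. Hofmann, C. Kenig, S. Mayboroda, J. Pipher, \emph{Square function/non-tangential maximal function estimates and the Dirichlet problem for non-symmetric elliptic operators}, J. Amer. Math. Soc. 28 (2015).

\bibitem[HKMP2]{HKMP2} S. Hofmann, C. Kenig, S. Mayboroda, J. Pipher, \emph{The regularity problem for second order elliptic operators with complex-valued bounded measurable coefficients}, Math. Ann. 361 (2015).

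\bibitem[JK]{JK} D. Jerison, C. Kenig, \emph{The Dirichlet problem in non-smooth domains}, Ann. of Math. 113 (1981).

\bibitem[KKiPT]{KKiPT} C. Kenig, B. Kirchheim, J. Pipher, T. Toro, \emph{Square functions and the $A_\infty$ property of elliptic measures}, J. Geom. Anal. 26 (2016).

\bibitem[KKPT]{KKPT} C. Kenig, H. Koch, J. Pipher, T. Toro, \emph{A new approach to absolute continuity of elliptic measure, with applications to non-symmetric equations}, Adv. Math. 153 (2000).

\bibitem[KP93]{KP93} C. Kenig, J. Pipher, \emph{The Neumann problem for elliptic equations with non-smooth coefficients}, Invent. Math. 113 (1993).

\bibitem[KP95]{KP95} C. Kenig, J. Pipher, \emph{The Neumann problem for elliptic equations with nonsmooth coefficients: Part II}, Duke Math. J. 81 (1995).

\bibitem[KP01]{KP01} C. Kenig, J. Pipher, \emph{The Dirichlet problem for elliptic equations with drift terms}, Publ. Mat. 45 (2001).

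\bibitem[MM]{MM} L. Modica, S. Mortola, \emph{Construction of a singular elliptic-harmonic measure}, Manuscripta Math. 33 (1980).

\bibitem[Mou]{Mou} M. Mourgoglou, \emph{On the $L^p$-Neumann problem for divergence form elliptic equations in the upper half-space}, arXiv:2611.24808.

\bibitem[MPT]{MPT} M. Mourgoglou, B. Poggi, X. Tolsa, \emph{Solvability of the Poisson--Dirichlet problem with interior data in $L^{p'}$-Carleson spaces and its applications to the $L^p$-regularity problem}, arXiv:2207.10554.

\bibitem[PPU]{PPU} M. Pasquariello, J. Pipher, M. Ulmer, \emph{The $L^p$ regularity problem for elliptic operators with transversally independent coefficients and BMO antisymmetric part}, arXiv:2611.41677.

\bibitem[She1]{Shen} Z. Shen, \emph{A relationship between the Dirichlet and regularity problems for elliptic equations}, Math. Res. Lett. 14 (2007).

\bibitem[She2]{ShenL} Z. Shen, \emph{Lectures on periodic homogenization of elliptic systems}, arXiv:1710.11257.

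\bibitem[Ulm1]{Ulm23} M. Ulmer, \emph{Solvability of the Dirichlet problem for a new class of elliptic operators}, arXiv:2311.00614.

\bibitem[Ulm2]{UlmR} M. Ulmer, \emph{The regularity problem with a weaker condition on only the transversal direction}, arXiv:2503.20453.

\bibitem[Ulm3]{Ulm25} M. Ulmer, \emph{Equivalence between solvability of the Dirichlet and Regularity problem under a mixed $L^1$--$L^\infty$ condition on $\partial_tA$}, arXiv preprint, first posted September 2025.

\bibitem[Zyg]{Zyg} A. Zygmund, \emph{Trigonometric series}, Vol. I, 2nd ed., Cambridge University Press, 1959.

\end{thebibliography}

\end{document}
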